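# Ellipticity of Parametric Integrands. Arbitrary Coefficients.

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe, in every dimension and codimension, the parametric integrands that are elliptic over all normed groups of coefficients. They are exactly the suprema of Crofton densities. More precisely, the infimum over all groups of the cost of filling the boundary of a flat cube equals the Crofton envelope of the integrand. The groups $(\mathbb Z/p)^N$ for a single prime $p$, taken with all norms, already give this infimum, and so does $\mathbb Z$. Thus the density contractors of De Pauw and Vasilyev, introduced as a sufficient condition for solving the Plateau problem with arbitrary coefficients, are also necessary for lower semicontinuity.

## Introduction

The direct method for a $k$-dimensional parametric integral in $\mathbb R^n$ requires that flat discs be minimizing. This is Almgren's condition of ellipticity [1], which we always take in its non-strict form. The condition involves all competing surfaces, and it is an old problem to express it through the integrand alone. For curves and hypersurfaces the answer is convexity.

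For $2\le k\le n-2$ there are several inequivalent notions of convexity, see Busemann, Ewald and Shephard [4]. Burago and Ivanov [2] proved that ellipticity for *real* chains means that the integrand extends to a norm on $\Lambda^k\mathbb R^n$; see also De Rosa, Lei and Young [8]. De Rosa and Kolasiński [7] obtained a sufficient condition for spanning sets.

Chains with coefficients in other normed groups [10, 13, 5] cannot in general be calibrated by forms. For two-dimensional Hausdorff area modulo 2, Burago and Ivanov [3] used a sum of absolute values of simple forms instead. De Pauw and Vasilyev [6] developed this into the notion of a *density contractor*. They showed that contractors give lower semicontinuity of Hausdorff mass, and existence of minimizers, regardless of the coefficients (see also [12]). As far as I know, it has remained open whether this is the only way for an integrand to be elliptic over all groups.

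We prove that it is. From the absence of a contractor we construct a finite group and a chain that costs less than a flat cube. The group consists of cochains, and its norm measures the size of cycles of the complementary dimension $n-k$. Limits of such cycles are rectifiable, so their tangent planes are given by $k$ linear equations. This is why only simple covectors enter the answer. We do not obtain a criterion for one prescribed group, such as $\mathbb Z/2$, and we do not decide which normed spaces have contractors for Hausdorff measure.

In §1 we recall the theory of chains. In §2 we study the Crofton envelope and compute an example. In §3 we construct the groups and prove the formula for the envelope (Theorem 3.1) and the criterion (Theorem 3.2). Throughout, $1\le k\le n-1$ and $m=n-k$.

## 1. Integrands and chains.

An *integrand* is a continuous function $\Psi$ on the cone of simple $k$-vectors of $\mathbb R^n$, positive away from zero, with $\Psi(t\xi)=|t|\Psi(\xi)$ for real $t$. For a $k$-simplex $\sigma$ we write $\Psi(\sigma)$ for the value of $\Psi$ on the tangent $k$-vector of length $\operatorname{vol}\sigma$.

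A *normed group* is a nonzero abelian group $G$ with a function $|\cdot|$ such that $|g-h|$ is a metric. For a polyhedral $G$-chain $T=\sum g_i\sigma_i$ with non-overlapping simplices, set $\Psi(T)=\sum|g_i|\Psi(\sigma_i)$. This is subadditive in $T$. The Euclidean integrand gives the mass $\mathbf M$, and the flat norm is $\mathbf F(T)=\inf_U\big(\mathbf M(T-\partial U)+\mathbf M(U)\big)$.

**Definition 1.1.** The *filling density* over $G$ at a unit simple $k$-vector $\xi$ is
$$\Psi_G(\xi)=\inf\frac{\Psi(T)}{|g|\operatorname{vol}D}.$$
Here $g\in G\setminus\{0\}$, $D$ is a $k$-cube in the plane of $\xi$, and $T$ is a polyhedral $G$-chain with $\partial T=g\,\partial D$. We call $\Psi$ *elliptic over $G$* if $\Psi_G=\Psi$ on unit simple $k$-vectors.

A rectifiable chain $Z$ has a mass measure $\|Z\|$ and, almost everywhere, a unit simple tangent multivector $\tau$. We use the following standard facts [10, 13, 5]; for $\mathbb Z/p$ see also [9, 4.2.26].

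**(F1)** If $G$ is finite, a sequence of chains in a fixed ball with $\mathbf M(Z)+\mathbf M(\partial Z)$ bounded has a subsequence converging in the flat norm to a *rectifiable* chain.

**(F2)** For an open set $U$, the quantity $\|Z\|(U)$ is lower semicontinuous under flat convergence.

**(F3)** Let $Z$ be a rectifiable $d$-chain and $\pi:\mathbb R^n\to\mathbb R^d$ a linear surjection. The slices $\langle Z,\pi,y\rangle$ are $0$-chains, defined for almost all $y$ and additive in $Z$. They satisfy
$$\int\mathbf F\langle Z,\pi,y\rangle\,dy\le C_\pi\mathbf F(Z),\qquad 
\int\|\langle Z,\pi,y\rangle\|(U)\,dy=\int_U|\det\pi|_\tau|\,d\|Z\|.$$

For a continuous weight $a:\mathbb R^n\to[1,2]$ put $E_a(T)=\int a\,\Psi(\tau)\,d\|T\|$. In particular, $E_1$ extends $\Psi(T)$ to rectifiable chains.

**Definition 1.2.** The *Plateau problem for $\Psi$ is solvable over $G$* if, for every weight $a$, closed ball $B$ and polyhedral $k$-chain $T$ in $B$, the functional $E_a$ attains its minimum among rectifiable $G$-chains in $B$ with boundary $\partial T$.

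The following is the usual rescaling argument.

**Proposition 1.1.** *If $\Psi$ is not elliptic over $G$, then $E_1$ is not lower semicontinuous under flat convergence, and the Plateau problem is not solvable over $G$.*

*Proof.* Let $\partial T=g\,\partial D$ and $\Psi(T)<\Psi(gD)$. Take a ball $B$ containing $T$ and $D$ in its interior. Given a chain $S$ in $B$ with the same boundary, divide $D$ into $N^k$ equal cubes, and let $S_N$ be the sum of the corresponding homothetic copies of $S$. Then $\partial S_N=\partial S$ and $E_1(S_N)\le E_1(S)$, and $S_N$ lies within $O(1/N)$ of $D$.

Writing $T-gD=\partial U$, we get $\mathbf F(T_N-gD)\le\mathbf M(U)/N$. This proves the first assertion.

Now take $a=1+\min(1,\operatorname{dist}(\cdot,D))$. The chains $S_N$ show that $E_a$ and $E_1$ have the same infimum, which is less than $\Psi(gD)$. A minimizer of $E_a$ would therefore be concentrated on $D$. By the constancy theorem it would equal $gD$, a contradiction. $\square$

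## 2. Crofton densities.

Let $\mathcal S$ be the compact set of unit simple $k$-covectors. An element $\eta=df^1\wedge\dots\wedge df^k$ of $\mathcal S$ represents a system of $k$ linear equations. The number $|\eta(\xi)|$ is the Jacobian of $f=(f^1,\dots,f^k)$ on a unit $k$-vector $\xi$.

**Definition 2.1.** A *Crofton density* is a function
$$\Phi_\nu(\xi)=\int_{\mathcal S}|\eta(\xi)|\,d\nu(\eta),$$
where $\nu$ is a finite positive measure. The *Crofton envelope* of $\Psi$ is
$$\Psi^c(\xi)=\max\{\Phi_\nu(\xi):\ \Phi_\nu\le\Psi\}.$$

Let $e_I$ be the coordinate $k$-vectors. Since $\sum_I|\eta(e_I)|\ge1$, the admissible measures have bounded mass, so the maximum is attained. The equality $\Psi^c(\xi)=\Psi(\xi)$ says that some average of linear maps onto the plane of $\xi$ preserves $\Psi$-area on that plane and increases it on no other plane. For Hausdorff measure, such an average is a density contractor in the sense of [6].

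The next two propositions are the arguments of [3, 6], stated for a general integrand.

**Proposition 2.1.** *For every normed group, $\Psi_G\ge\Psi^c$.*

*Proof.* Let $T=\sum g_i\sigma_i$ have boundary $g\,\partial D$, and let $f$ correspond to $\eta\in\mathcal S$. A compactly supported $k$-cycle in $\mathbb R^k$ vanishes, so $f_\#T=g\,f_\#D$. Comparing masses gives
$$\sum|g_i|\,|\eta(\sigma_i)|\ge|g|\,|\eta(\xi)|\operatorname{vol}D.$$
Integrate this against $\nu$. $\square$

**Proposition 2.2.** *If $\Psi=\Psi^c$, then every $E_a$ is lower semicontinuous on rectifiable chains over any normed group, and the Plateau problem is solvable over any finite normed group.*

*Proof.* Fix $\eta$ and an open set $U$. By (F3), flat convergence of chains implies, along a subsequence, flat convergence of almost all slices. By (F2), (F3) and Fatou's lemma, $\int_U|\eta(\tau)|\,d\|T\|$ is lower semicontinuous. By Fatou's lemma again, so is $\int_U\Phi_\nu(\tau)\,d\|T\|$.

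The number $E_a(T)$ is the supremum of the finite sums
$$\sum_i\big(\inf_{U_i}a\big)\int_{U_i}\Phi_{\nu_i}(\tau)\,d\|T\|,$$
where the $U_i$ are disjoint open sets and $\Phi_{\nu_i}\le\Psi$. Indeed, all but an arbitrarily small part of $\|T\|$ is carried by finitely many disjoint compact sets on which $a$ and $\tau$ are almost constant. Hence $E_a$ is lower semicontinuous. Existence follows from (F1). $\square$

We need a dual description of the envelope. Call a $k$-vector *primitive* if it equals $v_1\wedge\dots\wedge v_k$ for some basis $v_1,\dots,v_n$ of $\mathbb Z^n$. The planes of primitive vectors are the rational planes, and these are dense.

**Lemma 2.1.** *If $c>\Psi^c(\xi)$, there are finitely many primitive $k$-vectors $\zeta_i$ and numbers $w_i>0$ such that*
$$\sum w_i\Psi(\zeta_i)<c,\qquad \sum w_i|\eta(\zeta_i)|\ge|\eta(\xi)|\quad\text{for all }\eta\in\mathcal S.\tag{2.1}$$

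*Proof.* For $h\in C(\mathcal S)$, let $s(h)$ be the infimum of $\sum w_i\Psi(\zeta_i)$ over finite families with $\sum w_i|\eta(\zeta_i)|\ge h(\eta)$ on $\mathcal S$. The functional $s$ is finite and sublinear, and it vanishes when $h\le0$.

Put $h_0(\eta)=|\eta(\xi)|$. The Hahn–Banach theorem gives a linear functional $\nu\le s$ with $\nu(h_0)=s(h_0)$. It is positive, hence a measure. We have $\Phi_\nu\le\Psi$ on primitive vectors, and so everywhere by continuity and homogeneity. Thus $s(h_0)=\Phi_\nu(\xi)\le\Psi^c(\xi)<c$. $\square$

**Example 2.1.** Let $\omega$ be the standard symplectic form on $\mathbb R^4$, and let
$$\Psi_t(\xi)=|\xi|+t\,|\omega(\xi)|,\qquad t\ge0.$$
We claim that $\Psi_t^c=\Psi_t$ exactly when $t\le2$.

Through their self-dual and anti-self-dual parts, unit simple bivectors correspond to pairs $(u,v)\in S^2\times S^2$. The scalar product is $\frac12(u\cdot u'+v\cdot v')$, and $\omega(u,v)=u\cdot e$ for a fixed unit vector $e$.

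Let $\nu$ be the uniform measure of mass $4$ on the pairs $(e,v')$ with $v'\cdot v_0\ge0$. The mean of $|v\cdot v'|$ over any hemisphere is $\frac12$. Hence $\Phi_\nu(u,v)\le2|u\cdot e|+1$, with equality if $v=v_0$ and $u\cdot e\ge0$. This proves the claim for $t=2$. Orthogonal projections prove it for $t=0$, and convex combinations give $0\le t\le2$.

Conversely, let $\Phi_\nu\le\Psi_t$. Adding the inequalities at $(u,v)$ and $(-u,v)$, with $u\perp e$, gives $\int|v\cdot v'|\,d\nu\le2$ for every $v$. Averaging over $v$ shows that $\nu$ has mass at most $4$. So $\Phi_\nu(e,v)\le\frac12(4+2)=3$, whereas $\Psi_t(e,v)=1+t$.

## 3. Cochains as coefficients.

Fix a prime $p$, a unit simple $k$-vector $\xi$ and a number $c>\Psi^c(\xi)$. Choose orthonormal coordinates with $\xi=e_1\wedge\dots\wedge e_k$. Take $\zeta_1,\dots,\zeta_N$ and $w_1,\dots,w_N$ as in Lemma 2.1, and put $\zeta_0=\xi$.

For $0\le i\le N$, let $P_i$ be the plane of $\zeta_i$. Let $\pi_i:\mathbb R^n\to\mathbb R^m$ consist of the last $m$ coordinates in a basis of $\mathbb Z^n$ defining $\zeta_i$; for $i=0$ use the standard basis. Then $\pi_i^{-1}(\mathbb Z^m)=P_i+\mathbb Z^n$.

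For a unit simple $m$-vector $\tau$ we have $|\det\pi_i|_\tau|=|\zeta_i\wedge\tau|$, and $\zeta\mapsto\zeta\wedge\tau$ is a unit simple covector. So (2.1) gives
$$|\det\pi_0|_\tau|\le\sum_{i\ge1}w_i\,|\det\pi_i|_\tau|.\tag{3.1}$$

Cut $\mathbb R^n$ by all the hyperplanes on which a standard coordinate, or a component of some $\pi_i$, takes an integer value. Subdivide the resulting cells barycentrically. We obtain a $\mathbb Z^n$-periodic triangulation $X$ in which all integer boxes and all planes $\pi_i^{-1}(q)$, $q\in\mathbb Z^m$, are subcomplexes.

For a finitely supported cochain $z$ on $X$ with values in $\mathbb Z/p$, let $\#z$ be the number of simplices in its support. If $z$ has degree $k$, define two further numbers:

- $N_i(z)$ is the number of simplices of the support that lie in $P_i+\mathbb Z^n$;
- $A(z)$ is the number of $q\in\mathbb Z^m$ for which the value of $z$ on the oriented plane $\pi_0^{-1}(q)$ is nonzero.

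**Lemma 3.1.** *Let $R\to\infty$ along a sequence. Let $z_R$ be $k$-cochains modulo $p$, supported within $O(R)$ of the origin, with*
$$\#z_R=O(R^m),\qquad \#\delta z_R=O(R^{m-1}).$$
*Then, along a subsequence,*
$$A(z_R)\le\sum_{i\ge1}w_iN_i(z_R)+o(R^m).$$

*Proof.* Give every nonzero element of $\mathbb Z/p$ norm $1$. For a $k$-simplex $\sigma$, let $b_\sigma$ be its barycentre and $\sigma^\vee$ its oriented dual $m$-cell. The cell $\sigma^\vee$ meets the $k$-skeleton only at $b_\sigma$, where it crosses $\sigma$ with intersection number $1$. Duality takes $\delta$ to $\pm\partial$.

Let $Z_R$ be the chain $\sum z_R(\sigma)\sigma^\vee$ contracted by the factor $1/R$. Its support, its mass and the mass of its boundary are uniformly bounded. By (F1) we may assume that $Z_R$ converges to a rectifiable chain $Z$. Put
$$I_i=\int\mathbf M\langle Z,\pi_i,y\rangle\,dy.$$
Since $Z$ is rectifiable, (F3) and (3.1) give
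$$I_0\le\sum_{i\ge1}w_iI_i.\tag{3.2}$$
It remains to compare these integrals with the slices by lattice planes.

Fix $i$ and write $\pi=\pi_i$. For $q\in\mathbb Z^m$ the plane $\pi^{-1}(q)$ lies in the $k$-skeleton. So it misses $\partial\sigma^\vee$, and it misses all of $\sigma^\vee$ unless it contains $\sigma$. By periodicity there is $r\in(0,\frac12)$ such that, for $|v|<r$, the plane $\pi^{-1}(q+v)$ still misses every $\partial\sigma^\vee$, and misses every $\sigma^\vee$ with $\sigma\not\subset\pi^{-1}(q)$.

Orient the simplices of $\pi^{-1}(q)$ coherently. By invariance of degree, for almost every such $v$ the slice of each of their dual cells consists of boundedly many points of total multiplicity $1$, after a suitable choice of the orientation of the plane.

Let $Y_R$ be the union of the balls of radius $r/R$ centred at the points of $R^{-1}\mathbb Z^m$. Its indicator function converges weakly* in $L^\infty$ to the constant $\beta$, the volume of the $m$-ball of radius $r$. For $y$ in the ball centred at $q/R$, set
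$$S_R(y)=\sum_{\sigma\subset\pi^{-1}(q)}z_R(\sigma)\,[b_\sigma/R].$$
This chain is obtained from $\langle Z_R,\pi,y\rangle$ by moving boundedly many points for each $\sigma$ through a distance $O(1/R)$. Writing $S(y)=\langle Z,\pi,y\rangle$, we get from (F3)
$$\int_{Y_R}\mathbf F\big(S_R(y)-S(y)\big)\,dy\le C_\pi\mathbf F(Z_R-Z)+O\big(R^{-m-1}\#z_R\big)\longrightarrow0.\tag{3.3}$$

Put $S_R=S$ outside $Y_R$. Along a subsequence, $S_R(y)\to S(y)$ for almost every $y$. By (F2) and dominated convergence, $(\mathbf M(S)-\mathbf M(S_R))_+\to0$ in $L^1$. Therefore
$$\beta R^{-m}N_i(z_R)=\int_{Y_R}\mathbf M(S_R)\ge\int_{Y_R}\mathbf M(S)-o(1)=\beta I_i-o(1).\tag{3.4}$$

Now take $i=0$. The coefficients of a $0$-dimensional boundary add up to zero. So a $0$-chain whose coefficients have nonzero sum has flat norm at least $1$. By (3.3),
$$\beta R^{-m}A(z_R)\le\int_{Y_R}\mathbf F(S_R)\le\int_{Y_R}\mathbf M(S)+o(1)=\beta I_0+o(1).\tag{3.5}$$
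Combining (3.2), (3.4) and (3.5) proves the lemma. $\square$

**Theorem 3.1.** *For every integrand $\Psi$ and every unit simple $k$-vector $\xi$,*
$$\inf_G\Psi_G(\xi)=\Psi^c(\xi).$$
*The infimum may be taken over any one of the following classes:*

*(a) all normed groups;*

*(b) the finite groups $(\mathbb Z/p)^d$, $d\ge1$, with all norms, for a fixed prime $p$;*

*(c) the group $\mathbb Z$ with all norms.*

*Proof of Theorem 3.1.* By Proposition 2.1, it suffices to find groups in classes (b) and (c) with $\Psi_G(\xi)<c$.

Fix $0<\varepsilon\le1$ and give each $k$-simplex of $X$ the weight
$$w(\sigma)=\varepsilon+\sum_{i\ge1:\ \sigma\subset P_i+\mathbb Z^n}w_i.$$
For positive integers $L$ and $R$, put
$$D=[0,LR]^k,\qquad Q=D\times[0,R]^m,\qquad \Sigma=\partial D\times[0,R]^m.$$
We identify $D$ with $D\times\{0\}$. Using relative simplicial cochains, define
$$\Gamma=C^k(Q,\Sigma;\mathbb Z)\big/\delta C^{k-1}(Q,\Sigma;\mathbb Z).$$
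Equip $\Gamma$ and $\Gamma/p\Gamma$ with the quotient norms of $\|z\|=\sum w(\sigma)|z(\sigma)|$. Nonzero elements have norm at least $\varepsilon$, and balls are finite.

The group $\Gamma$ is free abelian of finite rank. Indeed, its subgroup $H^k(Q,\Sigma;\mathbb Z)\cong\mathbb Z$ has a quotient that embeds in $C^{k+1}(Q,\Sigma;\mathbb Z)$.

Let $1_\sigma$ be the cochain equal to $1$ on $\sigma$ and to $0$ on the other simplices. Consider the tautological $\Gamma$-chain
$$T_0=\sum_{\sigma\subset Q,\ \sigma\not\subset\Sigma}[1_\sigma]\,\sigma.$$
The coefficient of $\partial T_0$ on a $(k-1)$-simplex $\alpha\not\subset\Sigma$ of $Q$ is $[\delta1_\alpha]=0$. So $\partial T_0$ is supported in $\Sigma$.

Let $\operatorname{pr}:Q\to D$ be the projection. The boundary of $\operatorname{pr}_\#T_0$ lies in $\partial D$, and hence
$$\operatorname{pr}_\#T_0=gD\quad\text{for some }g\in\Gamma.$$
Let $\bar g$ be the image of $g$ in $\Gamma/p\Gamma$. We bound the cost of filling $g\,\partial D$ from above, and the norm of $\bar g$ from below.

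**Lemma 3.2.** *There is a polyhedral $\Gamma$-chain $T$ with $\partial T=g\,\partial D$ and*
$$\Psi(T)\le(LR+1)^k(R+1)^m\Big(\sum w_i\Psi(\zeta_i)+C\varepsilon\Big)+CL^{k-1}R^n,$$
*where $C$ does not depend on $\varepsilon$, $L$ or $R$.*

*Proof.* Modulo $\mathbb Z^n$, the simplices in $P_i+\mathbb Z^n$ tile the torus $P_i/(P_i\cap\mathbb Z^n)$, whose $\Psi$-area is $\Psi(\zeta_i)$. Thus the sum of $w(\sigma)\Psi(\sigma)$ over one period is at most $\sum w_i\Psi(\zeta_i)+C\varepsilon$. Each simplex has at most $(LR+1)^k(R+1)^m$ lattice translates in $Q$, and $|[1_\sigma]|\le w(\sigma)$. This bounds $\Psi(T_0)$ by the first term.

Order the vertices of $Q$, and let $H$ be the affine prism operator satisfying $\partial H+H\partial=\mathrm{id}-\operatorname{pr}_\#$. Put $T=T_0-H\partial T_0$. Then
$$\partial T=\operatorname{pr}_\#\partial T_0=g\,\partial D.$$

The chain $\partial T_0$ has $O(L^{k-1}R^{n-1})$ simplices, with coefficients of bounded norm. For each of them, $H$ produces $k$ simplices
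$$[v_0,\dots,v_j,\operatorname{pr}v_j,\dots,\operatorname{pr}v_{k-1}].$$
Of the $k$ consecutive edges of such a simplex, one has length $O(R)$ and the others have bounded length. Its volume is therefore $O(R)$. This gives the second term. $\square$

**Lemma 3.3.** *For fixed $\varepsilon$ and $L$, we have $\liminf_{R\to\infty}R^{-m}|\bar g|\ge1$.*

*Proof.* Take a generic point $x\in D$, and let $u(\sigma)\in\{0,\pm1\}$ be the multiplicity of $\operatorname{pr}_\#\sigma$ at $x$. Then $g=[u]$. The cochain $u$ is a relative cocycle. It takes the value $1$ on each relative cycle $D\times\{q\}$, where $q\in\mathbb Z^m\cap[0,R]^m$. Every integer cochain representing $\bar g$ has these two properties modulo $p$.

Suppose that $|\bar g|\le\theta R^m$ along a sequence, with $\theta<1$. Take a representative of least norm, reduce it modulo $p$, and extend it by zero to $X$. The resulting cochain $z$ satisfies
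$$\varepsilon\,\#z+\sum_{i\ge1}w_iN_i(z)\le\theta R^m.\tag{3.6}$$
Since $z$ vanishes on $\Sigma$, it is a cocycle on the whole slab $\mathbb R^k\times[0,R]^m$.

Fix $0<t<\frac14$. For an integer $j\in[tR,2tR]$, let $z^j$ equal $z$ on the simplices contained in
$$V_j=\mathbb R^k\times[j,R-j]^m,$$
and zero elsewhere. If $\delta z^j$ is nonzero on a simplex, that simplex is not contained in $V_j$. It therefore has a face that belongs to the support of $z$ and lies in $\partial V_j$.

The sets $\partial V_j$ are disjoint, and $\#z\le R^m/\varepsilon$ by (3.6). Hence we can choose $j$ so that $\#\delta z^j=O(R^{m-1})$. Lemma 3.1 applies to these cochains. We have
$$N_i(z^j)\le N_i(z),\qquad A(z^j)\ge(R-2j)^m\ge(1-4t)^mR^m.$$
With (3.6) this gives $(1-4t)^m\le\theta$, which is false for small $t$. $\square$

By Lemmas 3.2 and 3.3,
$$\limsup_{R\to\infty}\frac{\Psi(T)}{|\bar g|\operatorname{vol}D}\le\sum w_i\Psi(\zeta_i)+C\varepsilon+\frac CL.$$
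In view of (2.1), we can choose $\varepsilon$, $L$ and then $R$ so that
$$\Psi(T)<c\,|\bar g|\operatorname{vol}D.\tag{3.7}$$
Passing to a quotient group with the quotient norm does not increase $\Psi(T)$. Reducing $T$ modulo $p$ therefore proves (b), and with it (a).

For (c), the set $\{\gamma\in\Gamma:|\gamma|<|g|\}$ is finite. As $\Gamma$ is free, there is a homomorphism $\varphi:\Gamma\to\mathbb Z$ with $\varphi(g-\gamma)\ne0$ for every $\gamma$ in this set. Give $\varphi(\Gamma)\cong\mathbb Z$ the quotient norm. Then $|\varphi(g)|=|g|\ge|\bar g|$, and by (3.7) the chain $\varphi(T)$ proves (c).

*End of the proof of Theorem 3.1.*

**Theorem 3.2.** *For an integrand $\Psi$ and a prime $p$, the following are equivalent:*

1. *$\Psi$ is a supremum of Crofton densities, that is, it has a contractor at every plane;*
2. *$\Psi$ is elliptic over every normed group;*
3. *$\Psi$ is elliptic over every finite normed group of exponent $p$;*
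4. *$\Psi$ is elliptic over $\mathbb Z$ with every norm;*
5. *$E_1$ is lower semicontinuous under flat convergence over every finite normed group;*
6. *the Plateau problem for $\Psi$ is solvable over every finite normed group.*

*Proof.* Since $\Psi_G\le\Psi$, Theorem 3.1 gives the equivalence of 1–4. By Proposition 2.2, statement 1 implies 5 and 6. By Proposition 1.1, each of these implies 3. $\square$

**Remarks.** 1. Take for $\Psi$ the density of $k$-dimensional Hausdorff measure in a normed space. Then Hausdorff mass is lower semicontinuous for all coefficient groups if and only if every $k$-plane has a density contractor. So the hypothesis used in [6] for lower semicontinuity cannot be weakened.

2. The Hodge star preserves simplicity, and hence preserves condition 1. Therefore a $k$-dimensional integrand $\Psi$ is elliptic over all groups if and only if the $(n-k)$-dimensional integrand $\Psi\circ *$ is. The corresponding statement for graphs is false: quasiconvexity is not invariant under transposition [11].

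3. All the integrands $|\xi|+t|\omega(\xi)|$ of Example 2.1 are norms, and so they are elliptic over $\mathbb R$. They are elliptic over every normed group exactly when $t\le2$.
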